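\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bm,enumitem,mathptmx}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Gm}{{\mathbb G}_{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\Id}{\mathrm{id}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\piaone}{{\bpi}^{\A^1}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathbf{K}^{\mathrm{M}}}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf A short proof of Suslin's cancellation conjecture\\ for smooth varieties}}
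\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fasel showed that vector bundles of rank $d-1$ on a smooth affine $d$-fold over an algebraically closed field $k$ are cancellative when $d!\in k^\times$. We give a short proof. It bypasses the vanishing theorem on which the original argument rests, and it works in every characteristic.
\end{abstract}

\section{Introduction}

Let $X$ be an affine scheme of finite type and of dimension $d$ over a field $k$. Write $\mathcal V_n(X)$ for the set of rank $n$ vector bundles on $X$ up to isomorphism. The cancellation problem asks for which $n$ the map
\[
s_n\colon\mathcal V_n(X)\to\mathcal V_{n+1}(X),\qquad P\mapsto P\oplus\OO_X
\]
is injective. Bass proved that this holds for $n>d$. When $k$ is algebraically closed, Suslin proved it for $n=d$ \cite{Sus77a}, while Mohan Kumar showed that it can fail for $n=d-2$ \cite{MK85}. The injectivity of $s_{d-1}$ over such a field is known as Suslin's cancellation conjecture. For smooth $X$, and away from small characteristics, the case of stably free bundles is due to Fasel, Rao and Swan \cite{FRS12}, and that of threefolds to Asok and Fasel \cite{AF14}. After further progress by Du \cite{Du22} and Syed \cite{Sye22}, Fasel proved the conjecture for all smooth $X$ under the hypothesis $d!\in k^\times$ \cite{Fas21}. Our purpose is to give a short proof of his theorem, which also removes this hypothesis.

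\begin{thmintro}\label{thm:main}
Let $X$ be a smooth affine scheme of dimension $d\geq 3$ over an algebraically closed field $k$. Any two stably isomorphic vector bundles of rank $d-1$ on $X$ are isomorphic. In particular, $s_{d-1}$ is injective.
\end{thmintro}

Here is the argument. Let $P$ have rank $d-1$, and put $E=P\oplus\OO_X$ and $e=(0,1)$. A bundle stably isomorphic to $P$ is the quotient of $E$ by a nowhere vanishing section. It is therefore enough to show that the morphism of $X$-schemes
\[
\rho\colon\GL(E)\to E\setminus 0,\qquad g\mapsto ge
\]
is surjective on $\A^1$-homotopy classes of sections. Obstruction theory reduces this to the surjectivity of two maps of cohomology groups, in degrees $d-1$ and $d$. Suslin's matrices show that both cokernels are killed by a power of $(d-1)!$, once $P$ has been tensored with its determinant. Hence both cokernels vanish, because of the following result.

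\begin{thmintro}\label{thm:divisible}
Let $X$ be as above and connected.
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item The group $\Hh^{d}_\Nis(X,\mathcal M)$ is divisible for every abelian sheaf $\mathcal M$ on $X_\Nis$ which is Zariski locally the restriction of a strictly $\A^1$-invariant sheaf on $\mathrm{Sm}_k$.
\item The group $\Hh^{d-1}_\Nis(X,\KM_d)$ is divisible.
\end{enumerate}
\end{thmintro}

The proof in \cite{Fas21} compares $\BGL_{d-1}$ with the stable space $\BGL$. It treats one stage of the Moore--Postnikov tower with a Chern class formula of Du, and the next with the vanishing of $\Hh^d_\Nis(X,\piaone_d(\A^d\setminus0))$. That vanishing theorem relies on the comparison of motivic cohomotopy with van der Kallen's group, the divisibility results of \cite{FRS12}, Suslin's theorem on torsion in $\mathrm K_2$, Hermitian $K$-theory and, for $d=3$, the computation of $\piaone_3(\A^3\setminus0)$.

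None of this is needed here, for three reasons. First, since we use the unstable group $\GL(E)$, the top cohomology group only has to be divisible. Second, this divisibility does not depend on the sheaf: every closed point lies on a closed curve near which the sheaf is untwisted, and the Picard group of a smooth affine curve is divisible. Third, the determinant of $P\otimes\det P$ is a $d$-th power, which untwists the homotopy sheaves of $\GL(E)$ and replaces the Chern class computation.

Section \ref{sec:preliminaries} states the general results of motivic homotopy theory and the two theorems of Suslin that we use, and derives three lemmas. Section \ref{sec:cancellation} deduces Theorem \ref{thm:main} from Theorem \ref{thm:divisible}, which is proved in Section \ref{sec:divisibility}. The last paragraph of that proof is needed for Theorem \ref{thm:main} only when $\mathrm{char}(k)$ divides $(d-1)!$.

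\subsubsection*{Related works}

The strategy of combining a divisibility statement with the completability of factorial rows is Suslin's \cite{Sus77b}, and it also underlies \cite{FRS12}, \cite{Du22} and \cite{Fas21}. For $d\geq4$, Lemma \ref{lem:suslin} below is the argument of \cite[\S\S2.3--2.4]{Fas21}; it is close to the splitting of $\mathrm{SL}_d$ after inverting $(d-1)!$ in \cite{AFH22}. Lemma \ref{lem:witt} is well known in characteristic different from $2$ (see \cite{AF14}), and so is Theorem \ref{thm:divisible}(2) at primes different from the characteristic (see \cite{FRS12} and \cite[\S4]{Fas21}). We include proofs of all of these. Theorem \ref{thm:divisible}(1) has two precedents. Zero-cycles control the top cohomology of particular sheaves in \cite{AF14} and \cite{AF15}, and Picard groups of curves are used in \cite[\S2.2]{Fas21} to remove a twist in top degree.

In characteristic $0$, Asok, Bachmann and Hopkins have determined $\piaone_d(\A^d\setminus0)$ by means of their $\mathbb P^1$-suspension theorem \cite{ABH23}. Banerjee, Fasel and Lerbet have recently carried the method of \cite{Fas21}, vanishing theorem included, over to real varieties \cite{BFL26}. We use neither work.

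\section{Preliminaries}\label{sec:preliminaries}

From now on $k$ is algebraically closed and, unless stated otherwise, $X$ is a connected smooth affine $k$-scheme of dimension $d\geq3$. Cohomology without a subscript is Nisnevich cohomology. The small site $X_\Nis$ has cohomological dimension at most $d$, so $\Hh^d(X,-)$ is right exact. We write $\mathcal H(B)$ for the unpointed $\A^1$-homotopy category over a base $B$ \cite{MV99}, and $[-,-]_B$ for its sets of morphisms.

\subsection{Strictly $\A^1$-invariant sheaves}

We use the following results of Morel \cite{Mor12}. In them, $\mathbf M$ is a strictly $\A^1$-invariant sheaf on $\mathrm{Sm}_k$, $\mathbf M_{-c}$ is its $c$-th contraction, and $U$ is a smooth $k$-scheme.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} For a pointed space $F$, the sheaves $\piaone_i(F)$ with $i\geq2$ are strictly $\A^1$-invariant. If $F$ is $\A^1$-$(n-1)$-connected with $n\geq2$, they agree with the $S^1$-stable homotopy sheaves for $i\leq2n-2$ (Theorems 5.46, 6.1 and 6.61).
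\item\label{M2} An $n$-fold simplicial suspension is $\A^1$-$(n-1)$-connected. In particular, $\A^d\setminus0\simeq S^{d-1}\wedge\Gm^{\wedge d}$ is $\A^1$-$(d-2)$-connected. Moreover $\piaone_{d-1}(\A^d\setminus0)=\KMW_d$, and the degree identifies the group of homotopy classes of pointed self-maps with $\KMW_0(k)=\Z$ (Theorems 6.38 and 6.40, Corollary 6.43). Raising one coordinate to the $n$-th power has degree $n_\epsilon=n$ (Lemma 3.14). A matrix $h\in\GL_d(U)$ acts on $\KMW_d|_U$ as multiplication by $\langle\det h\rangle$ (see also \cite[\S6.2]{AF15}).
\item\label{M3} We have $\mathrm{Hom}(\KMW_d,\mathbf M)=\mathbf M_{-d}(k)$, naturally in $\mathbf M$ (Theorem 3.37).
\item\label{M4} If $x\in U$ has codimension $c$, then $\Hh^i_x(U,\mathbf M)=0$ for $i\neq c$. A choice of local parameters gives $\Hh^c_x(U,\mathbf M)\simeq\mathbf M_{-c}(k(x))$, naturally in $\mathbf M$ (Chapter 5).
\end{enumerate}

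Call a sheaf $\mathcal M$ on $X_\Nis$ \emph{admissible} if it satisfies the hypothesis of Theorem \ref{thm:divisible}(1). An example is the twist $\KMW_d(L)$ by a line bundle $L$, where a unit $a$ acts through $\langle a\rangle=1+\eta[a]$. This sheaf has a canonical projection onto $\KM_d$.

Statement \ref{M4} is local, so the coniveau spectral sequence of an admissible sheaf has only one row. Hence, for $Z\subset X$ closed, $\Hh^*_Z(X,\mathcal M)$ is the cohomology of the Rost--Schmid complex, whose term in degree $c$ is
\begin{equation}\label{eqn:RS}
\bigoplus_{x\in Z\cap X^{(c)}}\Hh^c_x(X,\mathcal M).
\end{equation}
For $\mathcal M=\KM_d$, this is the usual Gersten complex of Milnor $K$-theory.

\begin{lem}\label{lem:witt}
For every line bundle $L$ and every closed subset $Z\subset X$, the projection induces isomorphisms $\Hh^i_Z(X,\KMW_d(L))\to\Hh^i_Z(X,\KM_d)$ for $i=d-1,d$.
\end{lem}

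\begin{proof}
In degree $c$, the map of complexes \eqref{eqn:RS} is a sum of projections $\KMW_{d-c}(k(x))\to\KM_{d-c}(k(x))$. These are onto, so it suffices to show that they are injective for $c=d$ and $c=d-1$. We use the relations of \cite[\S3.1]{Mor12}, in particular that $\langle a\rangle$ depends only on the square class of $a$.

For $c=d$, the kernel is generated by the elements $\eta[a]=\langle a\rangle-1$ with $a\in k^\times$, and these are zero. For $c=d-1$, it is generated by the elements
\[
\eta[a][b]=(\langle a\rangle-1)[b]=[a](\langle b\rangle-1),
\]
which depend only on the square classes of $a,b\in k(x)^\times$. As $k(x)$ is the function field of a curve, Tsen's theorem gives a nontrivial solution of $at_1^2+bt_2^2=t_3^2$. Up to squares, the pair $(a,b)$ thus has one of the forms $(f,1-f)$, $(f,-f)$, $(f,1)$ or $(1,f)$. In each case the product of the two symbols is zero.
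\end{proof}

\subsection{The Postnikov tower over $X$}\label{sec:postnikov}

Let $Y$ be a smooth $X$-scheme pointed by a section. Take its $\A^1$-localization over $X$ and restrict it to $X_\Nis$. This is a pointed sheaf of spaces $\mathscr Y$ with $\pi_0(\mathscr Y(X))=[X,Y]_X$. We denote its homotopy sheaves by $\bpi_i(Y/X)$.

Localization commutes with restriction along smooth morphisms \cite[\S3]{MV99}. Therefore a pointed isomorphism $Y|_U\simeq U\times F$, with $U\subset X$ open and $F$ a pointed smooth $k$-scheme, induces isomorphisms
\begin{equation}\label{eqn:local}
\bpi_i(Y/X)|_U\simeq\piaone_i(F)|_U.
\end{equation}
The next lemma is all the obstruction theory we need.

\begin{lem}\label{lem:postnikov}
Let $\mathscr G\to\mathscr S$ be a morphism of pointed sheaves of spaces on $X_\Nis$. Suppose that $\mathscr S$ is $(d-2)$-connected and that $\Hh^i(X,\bpi_i\mathscr G)\to\Hh^i(X,\bpi_i\mathscr S)$ is onto for $i=d-1,d$. Then $\pi_0(\mathscr G(X))\to\pi_0(\mathscr S(X))$ is onto.
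\end{lem}

\begin{proof}
Replacing $\mathscr G$ by the homotopy fiber of $\mathscr G\to\tau_{\leq d-2}\mathscr G$, we may assume that it is also $(d-2)$-connected. Let $\mathscr F$ be either sheaf. Its Postnikov tower converges, by finiteness of the Nisnevich cohomological dimension \cite[\S2, Theorem 1.37]{MV99}. Since $\mathscr F$ is simply connected, the tower consists of principal fibrations \cite[Appendix B]{Mor12}. We get fiber sequences of spaces
\[
(\tau_{\leq n}\mathscr F)(X)\to(\tau_{\leq n-1}\mathscr F)(X)\to\mathrm K(\bpi_n\mathscr F,n+1)(X),
\]
natural in $\mathscr F$, in which the $j$-th homotopy group of the base is $\Hh^{n+1-j}(X,\bpi_n\mathscr F)$.

For $n>d$ the base is simply connected, so the first map is bijective on $\pi_0$ and surjective on $\pi_1$ at every base point. The Milnor sequence then gives $\pi_0(\mathscr F(X))=\pi_0((\tau_{\leq d}\mathscr F)(X))$.

For $n=d$ the base is connected with fundamental group $\Hh^d(X,\bpi_d\mathscr F)$, and $\tau_{\leq d-1}\mathscr F=\mathrm K(\bpi_{d-1}\mathscr F,d-1)$. Thus $\Hh^d(X,\bpi_d\mathscr F)$ acts on $\pi_0(\mathscr F(X))$ with orbit set $\Hh^{d-1}(X,\bpi_{d-1}\mathscr F)$, naturally in $\mathscr F$. An equivariant map that is onto on the acting groups and on the orbit sets is onto.
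\end{proof}

\subsection{Suslin matrices}

Put $N=(d-1)!$. We point $\A^d\setminus0$ by $e=(0,\ldots,0,1)$ and $\GL_d$ by the identity, and we let $r\colon\GL_d\to\A^d\setminus0$ be the map $g\mapsto ge$. Suslin's factorial theorem \cite{Sus77b} says that if $(a_1,\ldots,a_d)$ is unimodular over a commutative ring, then $(a_1^N,a_2,\ldots,a_d)$ is the last column of an invertible matrix.

\begin{lem}\label{lem:suslin}
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item There is a morphism $\sigma\colon\KMW_d\to\piaone_{d-1}(\GL_d)$ with $r_*\sigma=N$.
\item The cokernel of $r_*\colon\piaone_d(\GL_d)\to\piaone_d(\A^d\setminus0)$ is killed by $N^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Y=\A^d\setminus0$, and define $\mu\colon Y\to Y$ by $\mu(x)=(x_1^N,x_2,\ldots,x_d)$. Let $Y'$ be the affine quadric $\sum_{i=1}^dx_iy_i=1$, pointed by $(e,e)$. The projection $q\colon Y'\to Y$ to the $x$-coordinates is an affine bundle, hence an $\A^1$-weak equivalence. The factorial theorem gives $u\colon Y'\to\GL_d$ with $ru=\mu q$. The matrix $u(e,e)$ fixes $e$, so we may replace $u$ by $u\cdot u(e,e)^{-1}$ and assume that $u$ is pointed. On all homotopy sheaves we then have
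\[
r_*\circ u_*q_*^{-1}=\mu_*.
\]
By \ref{M2}, the class of $\mu$ is $N$ times the identity, so $\mu_*=N$ on $S^1$-stable homotopy sheaves. By \ref{M1}, this applies to $\piaone_i(Y)$ for $i\leq2d-4$. We obtain (a) with $\sigma=u_*q_*^{-1}$, and also (b) when $d\geq4$.

If $d=3$, then $N=2$. For every pointed $\A^1$-simply connected space $Y$, the EHP sequence \cite[Theorem 1]{AWW17} gives an exact sequence, natural in $Y$,
\[
\piaone_5(\Sigma\,Y\wedge Y)\to\piaone_3(Y)\to\piaone_4(\Sigma Y).
\]
In our case the outer terms are stable by \ref{M1} and \ref{M2}, so $\mu$ acts by $4$ on the left one and by $2$ on the right one. Hence $(\mu_*-4)(\mu_*-2)=0$ on $\piaone_3(Y)$. In other words $8=\mu_*(6-\mu_*)$, which factors through $r_*$.
\end{proof}

\subsection{Vector bundles}

A rank $n$ vector bundle $V$ on a smooth $k$-scheme $Y$ has a class $[V]\in[Y,\BGL_n]_k$. This class depends only on the isomorphism class of $V$ and is compatible with pull-back.

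\begin{thm}[Morel, Schlichting, Asok--Hoyois--Wendt; see \cite{AHW17}]\label{thm:representability}
If $Y$ is smooth and affine, then $V\mapsto[V]$ is a bijection $\mathcal V_n(Y)\to[Y,\BGL_n]_k$.
\end{thm}

\begin{thm}[Suslin \cite{Sus77a}]\label{thm:rankd}
On an affine $k$-scheme of finite type and of dimension at most $n$, stably isomorphic vector bundles of rank $n$ are isomorphic.
\end{thm}

\section{Cancellation through the orbit map}\label{sec:cancellation}

In this section we assume Theorem \ref{thm:divisible}. Let $P$ be a vector bundle of rank $d-1$ on $X$, and let $E=P\oplus\OO_X$. Let $G=\GL(E)$ be the $X$-scheme of automorphisms of $E$, pointed by the identity. Let $S=E\setminus0$ be the complement of the zero section in the total space of $E$, pointed by $e=(0,1)$. We study the orbit map
\[
\rho\colon G\to S,\qquad g\mapsto ge.
\]

A basis of $P$ over an open set $U$ identifies $\rho|_U$ with $\Id_U\times r$. By \eqref{eqn:local}, the sheaves $\bpi_i(S/X)$ are trivial for $i\leq d-2$ and admissible for $i\geq d-1$, and $\rho_*$ is locally isomorphic to $r_*$. A change of basis $h\in\GL_{d-1}(U)$ acts through the matrix $\mathrm{diag}(h,1)$, by conjugation on $\GL_d$ and linearly on $\A^d\setminus0$. In particular, \ref{M2} gives
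\[
\bpi_{d-1}(S/X)=\KMW_d(\det P).
\]

\begin{lem}\label{lem:glue}
If $\det P$ is a $d$-th power in $\mathrm{Pic}(X)$, then there is a morphism $\sigma_P$ of sheaves on $X_\Nis$ such that the composite
\[
\KMW_d\xrightarrow{\ \sigma_P\ }\bpi_{d-1}(G/X)\xrightarrow{\ \rho_*\ }\KMW_d(\det P)\longrightarrow\KM_d
\]
is $N$ times the projection.
\end{lem}

\begin{proof}
Fix an isomorphism $\det P\simeq L^{\otimes d}$. Cover $X$ by open sets on each of which $P$ has a basis whose exterior product is the $d$-th power of a generator of $L$. On an overlap, the change of basis $h$ has determinant $a^d$ for some unit $a$.

Conjugation by $\mathrm{diag}(h,1)$ equals conjugation by $a^{-1}\mathrm{diag}(h,1)$. The latter matrix has determinant $1$, so Zariski locally it is a product of elementary matrices $e_{ij}(b)$. Replacing each $b$ by $tb$, with $t\in\A^1$, gives a pointed homotopy from the identity to this conjugation. The conjugation therefore acts trivially on homotopy sheaves, and the local isomorphisms \eqref{eqn:local} glue to an isomorphism
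\[
\piaone_{d-1}(\GL_d)|_X\simeq\bpi_{d-1}(G/X).
\]
Let $\sigma_P$ be its composite with $\sigma$. The assertion is local, and locally it is Lemma \ref{lem:suslin}(a).
\end{proof}

\begin{prop}\label{prop:lifting}
If $\det P$ is a $d$-th power in $\mathrm{Pic}(X)$, then $\rho_*\colon[X,G]_X\to[X,S]_X$ is onto.
\end{prop}

\begin{proof}
By Lemma \ref{lem:postnikov}, it suffices to prove that
\[
\rho_*\colon\Hh^i(X,\bpi_i(G/X))\to\Hh^i(X,\bpi_i(S/X))
\]
is onto for $i=d-1$ and $i=d$.

For $i=d-1$, Lemma \ref{lem:witt} identifies both $\Hh^{d-1}(X,\KMW_d)$ and the target with $\Hh^{d-1}(X,\KM_d)$. By Lemma \ref{lem:glue}, the map $\rho_*\sigma_P$ then induces multiplication by $N$. This is onto by Theorem \ref{thm:divisible}(2).

For $i=d$, right exactness of $\Hh^d$ shows that the cokernel is $\Hh^d(X,\mathcal C)$, where $\mathcal C$ is the cokernel of $\bpi_d(G/X)\to\bpi_d(S/X)$. By Lemma \ref{lem:suslin}(b), the sheaf $\mathcal C$ is killed by $N^3$ locally, hence globally. So $\Hh^d(X,\mathcal C)$ is killed by $N^3$. It is also a quotient of $\Hh^d(X,\bpi_d(S/X))$, which is divisible by Theorem \ref{thm:divisible}(1). It is therefore zero.
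\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:rankd} settles the components of $X$ of dimension less than $d$, so we may assume that $X$ is connected. Let $P$ and $Q$ be stably isomorphic of rank $d-1$, and put $L=\det P$. The bundles $P\otimes L$ and $Q\otimes L$ have the same class in $\mathrm K_0(X)$, so they are stably isomorphic, and it suffices to prove that they are isomorphic. Since $\det(P\otimes L)=L^{\otimes d}$, we may assume from the start that $\det P$ is a $d$-th power.

Theorem \ref{thm:rankd} gives $Q\oplus\OO_X\simeq E$. Hence $Q\simeq E/\OO_Xv$ for some section $v\colon X\to S$. Let $T$ be the rank $d-1$ bundle on $S$ obtained by dividing the pull-back of $E$ by its tautological section, and let $p\colon G\to X$ be the projection. Then
\[
v^*T\simeq Q\qquad\text{and}\qquad\rho^*T\simeq p^*P.
\]
The second isomorphism holds because an automorphism $g$ of $E$ induces an isomorphism $E/\OO e\to E/\OO ge$.

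By Proposition \ref{prop:lifting}, there is a morphism $\gamma\colon X\to G$ in $\mathcal H(X)$ with $\rho\gamma=v$. We also have $p\gamma=\Id_X$, as $X$ is the final object. Since $X$ is smooth over $k$, forgetting the structure morphism defines a functor $\mathcal H(X)\to\mathcal H(k)$ \cite[\S3]{MV99}, so both equalities hold in $\mathcal H(k)$. In $[X,\BGL_{d-1}]_k$ we obtain
\[
[Q]=[T]\circ v=[T]\circ\rho\circ\gamma=[P]\circ p\circ\gamma=[P].
\]
Theorem \ref{thm:representability} now gives $Q\simeq P$.
\end{proof}

\section{Divisibility of the two cohomology groups}\label{sec:divisibility}

It remains to prove Theorem \ref{thm:divisible}. Its two parts are independent of each other and of Section \ref{sec:cancellation}.

\begin{proof}[Proof of Theorem \ref{thm:divisible}\textup{(1)}]
By \eqref{eqn:RS}, the group $\Hh^d(X,\mathcal M)$ is generated by the images of classes $\alpha\in\Hh^d_x(X,\mathcal M)$, with $x$ a closed point. We show that each such image lies in a divisible subgroup.

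Choose a principal open neighborhood $U=\{s\neq0\}$ of $x$ and an isomorphism $\mathcal M|_U\simeq\mathbf M|_U$, with $\mathbf M$ strictly $\A^1$-invariant. The level set $\{s=s(x)\}$ is closed in $X$, is contained in $U$, and has dimension at least $d-1$ at $x$. So there is an integral curve $C$ through $x$ which is \emph{closed in $X$ and contained in $U$}.

The group $\CH_0(C)$ is divisible. Indeed, it is a quotient of the Picard group of the normalization of $C$. As this normalization is affine, its Picard group is a quotient of the group of $k$-points of the Jacobian of its smooth completion.

By \ref{M3} and \ref{M4}, we have $\Hh^d_x(U,\mathbf M)\simeq\mathrm{Hom}(\KMW_d,\mathbf M)$, naturally in $\mathbf M$. Let $f\colon\KMW_d\to\mathbf M$ correspond to $\alpha$. Then $\alpha=f_*\beta$, where $\beta\in\Hh^d_x(U,\KMW_d)$ corresponds to the identity. The image of $\alpha$ in $\Hh^d(X,\mathcal M)$ therefore lies in the image of the homomorphism
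\[
\CH_0(C)=\Hh^d_C(U,\KM_d)\simeq\Hh^d_C(U,\KMW_d)\xrightarrow{f_*}\Hh^d_C(U,\mathbf M)\simeq\Hh^d_C(X,\mathcal M)\to\Hh^d(X,\mathcal M).
\]
Here the first isomorphism is Lemma \ref{lem:witt} applied to $U$, and the second is excision.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisible}\textup{(2)}]
Let $\ell$ be a prime, and let $R$ be the Gersten complex of $\KM_d$ on $X$. It ends with
\[
\bigoplus_{x\in X^{(d-2)}}\KM_2(k(x))\xrightarrow{\partial}\bigoplus_{x\in X^{(d-1)}}k(x)^\times\xrightarrow{\partial}\bigoplus_{x\in X^{(d)}}\Z.
\]
It suffices to prove that $\Hh^{d-1}(R/\ell)=0$. Indeed, every cocycle $z\in R^{d-1}$ can then be written $z=\partial w+\ell z'$, and $z'$ is a cocycle because $R^d$ is torsion free.

Suppose that $\ell\neq\mathrm{char}(k)$, and let $\mathscr H^j$ be the Zariski sheaf associated with $U\mapsto\Hh^j_{\text{\'et}}(U,\mu_\ell^{\otimes d})$. The Galois symbol maps $R/\ell$ to the Bloch--Ogus resolution of $\mathscr H^d$ \cite{BO74}, whose term in degree $c$ is $\bigoplus_{x\in X^{(c)}}\Hh_{\text{\'et}}^{d-c}(k(x),\mu_\ell^{\otimes(d-c)})$. By Kummer theory and the Merkurjev--Suslin theorem \cite{MS82}, this map is bijective in the three degrees displayed above. Hence $\Hh^{d-1}(R/\ell)$ is the term $E_2^{d-1,d}$ of the spectral sequence
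\[
E_2^{i,j}=\Hh^i_\Zar(X,\mathscr H^j)\Longrightarrow\Hh^{i+j}_{\text{\'et}}(X,\mu_\ell^{\otimes d}).
\]
Affine $d$-folds over $k$ have \'etale cohomological dimension at most $d$ \cite[VI, Theorem 7.2]{Mil80}. So $E_2^{i,j}$ vanishes for $j>d$, as well as for $i>d$, and no nonzero differential starts or ends in position $(d-1,d)$. Thus $E_2^{d-1,d}$ is a subquotient of $\Hh^{2d-1}_{\text{\'et}}(X,\mu_\ell^{\otimes d})$, which is zero since $2d-1>d$.

Suppose finally that $\ell=p=\mathrm{char}(k)$. Let $\kappa\colon\Omega^d_X\to\Omega^d_X$ be the Cartier operator; it is additive and satisfies $\kappa(f^p\omega)=f\kappa(\omega)$. By the theorems of Bloch--Gabber--Kato \cite[Theorem 2.1]{BK86} and Gros--Suwa \cite{GS88}, the complex $R/p$ is, through $\mathrm{dlog}$, the complex of global sections of a flasque resolution of the Zariski sheaf $\Omega^d_{X,\log}=\ker(1-\kappa)$ (see \cite{JSS14} for the comparison of the differentials). Since $X$ is affine and $d-1\geq2$, it suffices to show that $1-\kappa$ is onto on $\Omega^d(U)$ for every affine open $U\subset X$. We use a degree estimate that goes back to Anderson \cite{And00}. Choose generators $t_1,\ldots,t_m$ of the $k$-algebra $\OO(U)$ and finitely many generators $\omega_j$ of the module $\Omega^d(U)$. Let $V_n$ be the $k$-span of the forms $t^I\omega_j$ with $|I|\leq n$. Choose $c$ such that $\kappa(t^J\omega_j)\in V_c$ whenever all entries of $J$ are less than $p$. The formula $\kappa(t^{pI+J}\omega_j)=t^I\kappa(t^J\omega_j)$ gives $\kappa(V_n)\subset V_{\lfloor n/p\rfloor+c}\subset V_n$ for $n\geq2c$. Fix a basis of such a $V_n$, and write the coordinates of $\omega\in V_n$ as $y_i^p$. For $b\in V_n$, the equation $(1-\kappa)\omega=b$ becomes a system $y_i^p-\sum_ja_{ij}y_j=b_i$. This system defines a $k$-algebra of dimension $p^{\dim V_n}$, so it has a solution in $k$. As the $V_n$ exhaust $\Omega^d(U)$, the map $1-\kappa$ is onto.
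\end{proof}

\end{document}
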